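\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title[Stability of discrete subgroups of $\SL(m,\R)$]{Stability of discrete subgroups and primitive stable representations in $\SL(m,\R)$}
\author{Claude}
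\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a nowhere dense set, which Zariski dense representations of a free group or a closed surface group in $\SL(m,\R)$ stay discrete under perturbation. We first prove that such a representation is a limit of representations with dense image as soon as, for every $k$, some element has a non-real pair of eigenvalues in positions $k$ and $k+1$. Hence a Baire generic one either has dense image or sends every nontrivial element to a $k$-proximal matrix, for a fixed $k$. We then describe the closure of the set of redundant representations of a free group. For $m\geq4$ and every rank at least three, we find an open set of representations that are neither redundant nor primitive stable.
\end{abstract}

\maketitle

\section{Introduction}

Anosov representations, due to Labourie \cite{La} and Guichard--Wienhard \cite{GW}, play the role of convex cocompact representations in higher rank. In particular they stay discrete and faithful under small perturbations. For a free group $\Gamma$, Minsky \cite{Mi} required convex cocompact behavior only along primitive elements. The resulting \emph{primitive stable} representations form a domain of discontinuity for $\Out(\Gamma)$. I.~Kim and S.~Kim \cite{KK} developed this notion in higher rank (see also \cite{GGKW}) and showed that it goes beyond the Anosov condition. At the other extreme are the \emph{redundant} representations, which send some proper free factor onto a dense subgroup. Gelander and Minsky \cite{GM} proved that $\Out(\Gamma)$ acts on them minimally and ergodically. Lubotzky conjectured that almost every representation is of one of these two kinds; see \cite{Lu} and \cite[Section 3]{Ge}.

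To locate the frontier between the two kinds, one has to know when a free subgroup can be made dense by a small perturbation. In $\mathrm{PSL}(2,\C)$ the answer is Sullivan's stability theorem \cite{Su}. It has two steps. If a free group cannot be made dense, then all its nontrivial elements are loxodromic, and they stay so under perturbation. Such a group is then convex cocompact.

Potrie \cite[Question 5]{Po} and Kassel \cite{Ka} asked for a higher rank version. Tsouvalas showed that stability does not imply the Anosov property for certain free products of rigid lattices \cite{Ts1} and certain virtually free groups with torsion \cite{Ts2}. For free groups and surface groups in $\SL(m,\R)$, even the first step of Sullivan's theorem has been missing. The difficulty is that a matrix with two eigenvalues of equal modulus can still generate an undistorted cyclic group. Carvajales, Lessa and Potrie \cite{CLP} constructed Zariski dense undistorted free subgroups of $\SL(3,\R)$ that are not limits of Anosov representations. They also proved instability in special cases, among them the reducible non-Anosov representations.

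Our main theorem supplies the first step for every $m\geq3$. Let $G=\SL(m,\R)$, and list the eigenvalues of $g\in G$ so that $|\lambda_1|\geq\cdots\geq|\lambda_m|$. For $1\leq k\leq m-1$, the matrix $g$ is \emph{$k$-proximal} if $|\lambda_k|>|\lambda_{k+1}|$. We call $g$ a \emph{$k$-rotation} if $\lambda_k,\lambda_{k+1}$ are non-real conjugates and no other eigenvalue has their modulus. Being a $k$-rotation is an open condition.

\begin{theorem}\label{main}
Let $\Gamma$ be a non-abelian free group of finite rank, or the fundamental group of a closed orientable surface of genus at least two. Let $\rho:\Gamma\to\SL(m,\R)$ be Zariski dense. Suppose that $\rho(\Gamma)$ contains a $k$-rotation for every $k=1,\ldots,m-1$. Then $\rho$ is a limit of representations with dense image, and also a limit of non-faithful representations.
\end{theorem}

For free groups, Zariski density can be dropped, because it holds on a dense set. The conclusion was known when $\rho$ itself has dense image, by a theorem of Glutsyuk for free groups \cite{Gl}. The content of Theorem \ref{main} is the case of discrete $\rho$.

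A dense subgroup contains $k$-rotations for all $k$, so the criterion is sharp. Let $\cZ\subset\Hom(\Gamma,G)$ be the set of Zariski dense representations and $\cE\subset\cZ$ the set of those with dense image. Let $\cS_k\subset\cZ$ be the interior of the set of representations whose image contains no $k$-rotation. It contains the Zariski dense $k$-Anosov representations.

\begin{theorem}\label{dich}
Let $\Gamma$ be as in Theorem \ref{main}.
\begin{enumerate}
\item The set $\cE\cup\cS_1\cup\cdots\cup\cS_{m-1}$ is open and dense in $\cZ$.
\item Every representation in $\cS_k$ is discrete and faithful.
\item Outside a countable union of nowhere dense algebraic subsets, every $\rho\in\cS_k$ sends all nontrivial elements to $k$-proximal matrices.
\end{enumerate}
\end{theorem}

For $m=3$ there is no exceptional set in the description of stability.

\begin{corollary}\label{three}
Let $\Gamma$ be as in Theorem \ref{main} and let $\rho:\Gamma\to\SL(3,\R)$ be Zariski dense. The following are equivalent.
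\begin{enumerate}
\item Every representation near $\rho$ is faithful.
\item Every representation near $\rho$ has discrete image.
\item For every representation near $\rho$, all eigenvalues of all elements are real.
\end{enumerate}
\end{corollary}

We do not prove the second step of Sullivan's theorem. We do not know whether the $k$-Anosov representations are dense in $\cS_k$, and Potrie's question for free subgroups of $\SL(m,\R)$ remains open. Theorem \ref{dich} reduces its generic form to the uniformity of one eigenvalue gap that is already positive on every element.

For the dynamics of $\Out(\Gamma)$, the first step is enough to identify the closure of the ergodic part.

\begin{theorem}\label{red}
Let $\Gamma$ be a free group of rank at least three. The closure of the set of redundant representations in $\Hom(\Gamma,\SL(m,\R))$ equals the closure of the set of $\rho$ for which, for some proper free factor $A$, the group $\rho(A)$ contains a $k$-rotation for every $k$. For $m=3$, it equals the closure of the set of $\rho$ sending some primitive element to a matrix with a non-real eigenvalue. No domain of discontinuity for $\Out(\Gamma)$ meets this closure.
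\end{theorem}

Outside this closure every proper free factor omits some index $k$. Primitive stability asks for one index that serves all factors. The next theorem shows that this is a real restriction, so that Lubotzky's conjecture is false for $\SL(m,\R)$, $m\geq4$, in every rank at least three.

\begin{theorem}\label{lub}
Let $m\geq4$ and let $\Gamma$ be a free group of rank $r\geq3$. There is a nonempty open set in $\Hom(\Gamma,\SL(m,\R))$ in which no representation is primitive stable, but the restriction to every proper free factor is $1$-Anosov or $2$-Anosov. It contains no redundant representation, and it projects into a domain of discontinuity for $\Out(\Gamma)$.
\end{theorem}

The proof of Theorem \ref{main} is modeled on the dichotomy of Bonatti, D\'iaz and Pujals \cite{BDP} in smooth dynamics. There one may perturb independently along an orbit, whereas we have only finitely many parameters. The high powers of a $k$-rotation sweep out a projective line of flags, and a very small change of the angle then makes two flags non-transverse. Rotations are used to sweep out lines in $\SL(3,\R)$ in \cite{CLP} and \cite{DH}. We show that such a tangency can be created inside any submanifold of large enough dimension. This lets us impose $m(m-1)/2$ tangencies in succession, descending the Bruhat order, until two non-commuting elements fix the same flag. Theorem \ref{lub} adapts the primitive stable pairs of Gelander and Minsky \cite{GM} to a single simple group.

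\section{Preliminaries}

Throughout, $G=\SL(m,\R)$ with $m\geq3$, and $\mathfrak g$ is its Lie algebra. For a matrix $h$, we write $\delta_j(h)$ for its leading principal $j\times j$ minor, with $\delta_0=1$, and $\sigma_1(h)\geq\cdots\geq\sigma_m(h)$ for its singular values.

\subsection{Free factors and Whitehead graphs}\label{wh}
Fix a basis of a free group. The Whitehead graph of a cyclically reduced word has the basis elements and their inverses as vertices. It has an edge joining $x$ to $y^{-1}$ whenever $xy$ occurs in the cyclic word. If the word is conjugate into a proper free factor, then this graph is disconnected or has a cut vertex \cite{St}.

\subsection{Domination and primitive stability}\label{dom}
A representation $\rho$ of a finitely generated group is \emph{$k$-Anosov} if there are $c,\epsilon>0$ such that
\begin{equation}\label{gap}
\sigma_k(\rho(w))/\sigma_{k+1}(\rho(w))\geq ce^{\epsilon|w|}
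\end{equation}
for all $w$. This agrees with the original definition by \cite{KLP,BPS}.

Let $\Omega$ be a closed shift-invariant set of bi-infinite reduced words in a free group. We say that $\rho$ is \emph{$k$-dominated on $\Omega$} if \eqref{gap} holds for all finite subwords $w$ of elements of $\Omega$. By \cite{BG} this is equivalent to the existence of a dominated splitting over $\Omega$. Hence it is an open condition on $\rho$, and the constants are locally uniform.

Following \cite{KK}, a representation is \emph{primitive stable} if its orbit map sends the axes of primitive elements to uniform Morse quasigeodesics, for some symmetric face of the Weyl chamber. We only need the following consequence: there is $k\leq m/2$ such that every primitive element has $k$-proximal image.

\subsection{Generic representations}
Let $\Gamma$ be as in Theorem \ref{main}. The set $\cZ$ is open in $\Hom(\Gamma,G)$ \cite[Proposition 8.2]{AB}. It consists of smooth points of $\Hom(\Gamma,\SL(m,\C))$ and is a real analytic manifold with
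\[
\dim\cZ=(1-\chi(\Gamma))\dim G\geq2\dim G .
\]
Its tangent space at $\rho$ is the space $Z^1(\Gamma,\mathfrak g)$ of cocycles, and the coboundaries form a subspace of dimension $\dim G$ \cite{Go}. A Zariski dense subgroup of $G$ is discrete or dense, since the Lie algebra of its closure is an ideal. The set $\cE$ is open \cite[Section 3]{GM}.

\begin{definition}
A representation $\rho\in\cZ$ is \emph{generic} if, for every $\gamma\neq1$, the eigenvalues of $\rho(\gamma)$ satisfy a relation $\lambda_1^{p_1}\cdots\lambda_m^{p_m}=1$ with $p_i\in\mathbb Z$ only when $p_1=\cdots=p_m$.
\end{definition}

\begin{lemma}\label{generic}
The non-generic representations form a countable union of nowhere dense algebraic subsets of $\cZ$. Let $\rho$ be generic and $\gamma\neq1$. Then:
\begin{enumerate}
\item the eigenvalues of $\rho(\gamma)$ are simple, and two of them have the same modulus only if they are conjugate;
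\item the arguments of the eigenvalues in the upper half-plane, together with $\pi$, are linearly independent over $\mathbb Q$.
\end{enumerate}
In particular $\rho$ is faithful, and for each $k$ the matrix $\rho(\gamma)$ is either $k$-proximal or a $k$-rotation.
\end{lemma}

\begin{proof}
The variety $\Hom(\Gamma,\SL(m,\C))$ is irreducible; for surface groups see \cite{RBC}. The group $\Gamma$ is residually free \cite{Ba}, and nontrivial word maps on $\SL(m,\C)$ are dominant \cite{Bo}. So $\rho\mapsto\rho(\gamma)$ is dominant for $\gamma\neq1$. Each forbidden relation, taken in all orderings of the eigenvalues, therefore defines a proper subvariety. A proper subvariety contains no open set of smooth real points. This proves the first assertion.

A failure of (1) gives a relation $\lambda_i=\lambda_j$ or $\lambda_i\bar\lambda_i=\lambda_j\bar\lambda_j$. A failure of (2) gives a relation $\prod(\lambda_i/\bar\lambda_i)^{q_i}=1$. In each case the exponents have sum zero and do not all vanish, so the relation is forbidden.
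\end{proof}

\begin{lemma}\label{zass}
Every non-faithful $\rho_1\in\cZ$ lies in the closure of $\cE$.
\end{lemma}

\begin{proof}
The kernel of $\rho_1$ contains two non-commuting elements $\eta,\eta'$, and they generate a free group. For generic $\rho$ near $\rho_1$, the matrices $\rho(\eta)$ and $\rho(\eta')$ generate a free group and lie in a Zassenhaus neighborhood of the identity \cite[Chapter 8]{Ra}. So $\rho(\Gamma)$ is not discrete, and hence it is dense.
\end{proof}

\subsection{Flags and relative position}\label{flags}
Let $\cF$ be the variety of full flags in $\R^m$ and $f_\infty$ the standard flag. The orbits $O_w$ of $G$ on $\cF\times\cF$ are indexed by the permutations $w$ of $m$ letters. The longest permutation gives the open orbit. The identity $e$ gives the diagonal, which has codimension $m(m-1)/2$.

Let $\cF_k$ be the variety of flags with the $k$-dimensional subspace omitted, and let $p_k:\cF\times\cF\to\cF\times\cF_k$ be the projection. Its fibers are projective lines. We use the following standard consequence of the Bruhat decomposition. For every $w'\neq e$ there are an index $k$, a permutation $w$ shorter than $w'$, and a $G$-orbit $\bar O\subset\cF\times\cF_k$ with
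\begin{equation}\label{bruhat}
p_k^{-1}(\bar O)=O_{w'}\sqcup O_w .
\end{equation}
Moreover $O_{w'}$ is open in this union, and $p_k$ maps $O_w$ diffeomorphically onto $\bar O$.

\section{Angles of rotations}

A $k$-rotation is \emph{pure} if it is $j$-proximal for all $j\neq k$. The \emph{angle} of a $k$-rotation is the number $\theta\in(0,\pi)$ for which $\lambda_k,\lambda_{k+1}$ have arguments $\pm\theta$. If $\rho_0(b)$ is a $k$-rotation, then the angle $\theta_b(\rho)$ of $\rho(b)$ is an analytic function near $\rho_0$. In this section we show that a single $k$-rotation produces enough pure ones for their angles to detect every nontrivial deformation.

\subsection{Two lemmas on powers}
Consider a block diagonal matrix
\begin{equation}\label{block}
a=\diag(\mu_1R_1,\ldots,\mu_sR_s),\qquad\mu_1>\cdots>\mu_s>0,
\end{equation}
where $R_i$ is an orthogonal matrix of size $d_i\in\{1,2\}$. Suppose that $\delta_j(h)\neq0$ whenever $j=d_1+\cdots+d_i$. Then $h=LDU$, where $L$ and $U$ are block lower and block upper unipotent, and $D=\diag(M_1(h),\ldots,M_s(h))$.

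\begin{lemma}\label{asym}
Let $n\to\infty$ along a sequence for which $R_i^n\to R_i'$ for all $i$. Then the eigenvalues of $a^nh$ are $\mu_i^n(\nu+o(1))$, where $1\leq i\leq s$ and $\nu$ runs over the eigenvalues of $R_i'M_i(h)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the spectral projection of $\wedge^ja$ for its eigenvalues of largest modulus. Then $(\wedge^jU)\Pi=\Pi$ and $\Pi(\wedge^jL)=\Pi$. Hence
\[
\tr\wedge^j(a^nh)=\tr\wedge^j(a^nD)+o(\|\wedge^ja^n\|).
\]
Fix $i$ and put $p=d_1+\cdots+d_{i-1}$. Substitute $X=\mu_i^nY$ in $\det(X-a^nh)$ and divide by $\|\wedge^pa^n\|\mu_i^{n(m-p)}$. This number is at least $\|\wedge^ja^n\|\mu_i^{n(m-j)}$ for every $j$, so the error terms tend to zero. The limit is the same as for $a^nD$, namely a nonzero multiple of $Y^{m-p-d_i}\det(Y-R_i'M_i(h))$. The lemma follows from the continuity of roots.
\end{proof}

\begin{lemma}\label{sml}
Let $c$ be an element of a real linear algebraic group, and suppose that $\langle c\rangle$ has Zariski connected closure $C$. If a polynomial $P$ vanishes at $c^n$ for infinitely many $n>0$, then $P(1)=0$.
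\end{lemma}

\begin{proof}
The sequence $P(c^n)$ satisfies a linear recurrence. By the Skolem--Mahler--Lech theorem \cite{Le}, it vanishes on an infinite arithmetic progression. The Zariski closure of the corresponding powers of $c$ is a coset of a closed subgroup of finite index in $C$. So it is all of $C$.
\end{proof}

\subsection{Differentials of angles}

\begin{proposition}\label{angles}
Let $\rho_0$ be generic, and suppose that $\rho_0(\Gamma)$ contains a $k$-rotation. Let $\xi\in T_{\rho_0}\cZ$ be a cocycle that is not a coboundary. Then there is $b\in\Gamma$ such that $\rho_0(b)$ is a pure $k$-rotation and $d\theta_b(\xi)\neq0$.
\end{proposition}

\begin{proof}
We identify $\Gamma$ with $\rho_0(\Gamma)$. The cocycle $\xi$ defines a homomorphism $\gamma\mapsto\hat\gamma$ from $\Gamma$ to the tangent group $TG=G\ltimes\mathfrak g$, where $\hat\gamma$ is the derivative of $\rho(\gamma)$ in the direction $\xi$.

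The image of this homomorphism is Zariski dense. Indeed, its Zariski closure maps onto $G$ and meets $\mathfrak g$ in an $\mathrm{Ad}(G)$-invariant subspace. If this subspace were zero, the closure would be the graph of a continuous cocycle $G\to\mathfrak g$. Since $H^1(G,\mathfrak g)=0$, the cocycle $\xi$ would be a coboundary.

Consider the tangent vectors, based at matrices with simple eigenvalues, that annihilate some ratio $\lambda_i/\lambda_j$ with $i\neq j$. They lie in a proper algebraic subset of $TG$. For a $k$-rotation we have $\lambda_k/\lambda_{k+1}=e^{\pm2i\theta}$. So it suffices to prove that the Zariski closure $Y$ of
\[
\{\hat b\ |\ b\in\Gamma\text{ is a pure $k$-rotation}\}
\]
is all of $TG$.

Let $a\in\Gamma$ be a $k$-rotation. By Lemma \ref{generic} its powers are also $k$-rotations. After passing to a power and changing the basis of $\R^m$, we may assume the following.
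\begin{itemize}
\item The Zariski closure of $\langle\hat a\rangle$ is connected.
\item The matrix $a$ has the form \eqref{block}, with $R_i=1$ when $d_i=1$.
\item The $2\times2$ blocks $R_i$ are rotations, and their simultaneous positive powers are dense in the corresponding torus.
\end{itemize}
Let $i_0$ be the block in positions $k,k+1$. Call $h\in G$ \emph{admissible} if the blocks $M_i(h)$ are defined and no $2\times2$ block has orthogonal columns. The inadmissible matrices form a proper algebraic subset of $G$.

We claim that $\hat h\in Y$ whenever $h\in\Gamma$ is admissible and $\det M_{i_0}(h)>0$. Each $2\times2$ block $M_i(h)$ has distinct singular values. So for $i\neq i_0$ there is a rotation $R_i'$ such that $R_i'M_i(h)$ is symmetric, with eigenvalues of distinct moduli. There is also a rotation $R_{i_0}'$ such that $R_{i_0}'M_{i_0}(h)$ has trace zero, because the trace changes sign when the rotation is multiplied by $-1$. This last matrix has positive determinant, so its eigenvalues are not real. Choose $n\to\infty$ with $R_i^n\to R_i'$ for all these $i$. By Lemma \ref{asym}, $a^nh$ is a pure $k$-rotation for infinitely many $n$. For those $n$ we have $\hat a^n\hat h\in Y$. Lemma \ref{sml} gives $\hat h\in Y$, which proves the claim.

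Now let $g\in\Gamma$ be such that $g$ and $g^2$ are admissible, and put $h_n=ga^ng$. By Lemma \ref{sml}, $h_n$ is admissible for all large $n$. For $j=k\pm1$ the matrix $\wedge^ja$ has a simple eigenvalue $\delta_j(a)$ of largest modulus, so
\[
\delta_j(h_n)=\delta_j(a)^n\bigl(\delta_j(g)^2+o(1)\bigr).
\]
It follows that, for large $n$,
\[
\det M_{i_0}(h_n)=\frac{\delta_{k+1}(h_n)}{\delta_{k-1}(h_n)}
=\mu_{i_0}^{2n}\left(\frac{\delta_{k+1}(g)^2}{\delta_{k-1}(g)^2}+o(1)\right)>0 .
\]
By the claim, $\hat g\hat a^n\hat g\in Y$ for all large $n$. Lemma \ref{sml} gives $\hat g^2\in Y$. The elements $\hat g$ under consideration are Zariski dense in $TG$, and the squaring map of $TG$ is dominant. Therefore $Y=TG$.
\end{proof}

\section{Tangencies and flag varieties}

In this section we prove Theorem \ref{main}. Let $\rho_0$ be a generic representation whose image contains a $k$-rotation for every $k$. By Zariski density there is $u\in\Gamma$ such that the eigenvalues of $\rho_0(u)$ are real with distinct moduli \cite{BL}. Every sufficiently small neighborhood $U$ of $\rho_0$ in $\cZ$ has the following two properties.
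\begin{itemize}
\item[(U1)] On $U$ we have $\rho(u)=E(\rho)A(\rho)E(\rho)^{-1}$. Here $E$ and $A$ are analytic, and $A$ is diagonal with entries of strictly decreasing modulus.
\item[(U2)] For each $k$ there is a finite set $B_k\subset\Gamma$ such that $\rho(b)$ is a pure $k$-rotation for all $b\in B_k$ and $\rho\in U$. At every point of $U$, the common kernel of the $d\theta_b$, $b\in B_k$, has dimension at most $\dim G$.
\end{itemize}
Property (U2) holds at $\rho_0$ by Proposition \ref{angles}, and it is an open condition. We fix such a neighborhood $U$.

Let $x(\rho)=E(\rho)f_\infty$ be the attracting flag of $\rho(u)$. For $g\in\Gamma$ put
\[
\Delta_j^g(\rho)=\delta_j\bigl(E(\rho)^{-1}\rho(g)E(\rho)\bigr).
\]
This function vanishes when the $j$-plane of $\rho(g)x(\rho)$ is not transverse to the repelling $(m-j)$-plane of $\rho(u)$.

\subsection{Creating one tangency}

\begin{lemma}\label{tangency}
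Let $Z\subset U$ be a nonempty submanifold with $\dim Z>\dim G$, and let $1\leq k\leq m-1$. Then there are $g\in\Gamma$ and $\rho_1\in Z$ such that
\[
\Delta_k^g(\rho_1)=0,\qquad d\Delta_k^g|_{T_{\rho_1}Z}\neq0,\qquad\Delta_j^g(\rho_1)\neq0\ \text{ for }j\neq k .
\]
\end{lemma}

\begin{proof}
By (U2) there are $b\in B_k$ and a smooth arc $I\subset Z$ along which $\theta_b$ has nonzero derivative. We regard all quantities as functions on $I$, and we omit $\rho$ from the notation. We can write $\Delta_j^g=\omega_j(gv_j)$, where $v_j\in\wedge^j\R^m$ and the linear form $\omega_j$ are nonzero and depend smoothly on the point of $I$.

For $j\neq k$, the matrix $\wedge^jb$ has a single eigenvalue $\Lambda_j$ of largest modulus. It is real and simple, and we denote its spectral projection by $\Pi_j$. The matrix $\wedge^kb$ has two eigenvalues $\Lambda_ke^{\pm i\theta_b}$ of largest modulus, with $\Lambda_k$ real. They are simple, with spectral projections $\Pi_k$ and $\overline{\Pi}_k$.

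The representations $\wedge^j\C^m$ are irreducible. So by Zariski density there are $g_1,g_2\in\Gamma$ such that the numbers
\[
c_j=\omega_j(g_1\Pi_jg_2v_j),\qquad j=1,\ldots,m-1,
\]
are all nonzero at a given point of $I$. After shrinking $I$, they are bounded away from zero on $I$. For $g=g_1b^ng_2$ we get
\begin{align*}
\Lambda_j^{-n}\Delta_j^g&=c_j+\epsilon_{j,n}\qquad(j\neq k),\\
\Lambda_k^{-n}\Delta_k^g&=2|c_k|\cos(n\theta_b+\arg c_k)+\epsilon_{k,n},
\end{align*}
where the errors tend to zero in $C^1(I)$.

For large $n$ the first expression has no zero. The phase in the second expression has derivative comparable to $n$, so the second expression has a zero in the interior of $I$. At this zero the cosine is $o(1)$. Hence the derivative there is comparable to $n$, and in particular it is nonzero.
\end{proof}

\subsection{Descending the Bruhat order}
For $\gamma\in\Gamma$ define
\[
\Phi_\gamma:U\to\cF\times\cF,\qquad\Phi_\gamma(\rho)=\bigl(x(\rho),\rho(\gamma)x(\rho)\bigr).
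\]

\begin{proposition}\label{descent}
There are $\gamma\in\Gamma$ and a point of $U$ at which $\Phi_\gamma$ meets the diagonal transversally.
\end{proposition}

\begin{proof}
Call a permutation $w$ \emph{attained} if some $\Phi_\gamma$ meets $O_w$ transversally at some point of $U$. The longest permutation is attained, because its orbit is open and $\rho_0(\Gamma)$ is Zariski dense. Suppose that $w'\neq e$ is attained by $\gamma$, and let $k$, $w$ and $\bar O$ be as in \eqref{bruhat}. It suffices to show that $w$ is attained.

Let $Z$ be the set of points at which $\Phi_\gamma$ meets $O_{w'}$ transversally. It is a nonempty submanifold, and
\[
\dim Z\geq2\dim G-m(m-1)/2>\dim G .
\]
Take $g$ and $\rho_1\in Z$ from Lemma \ref{tangency}. We show that $\gamma u^ng$ attains $w$ for all large $n$.

We first compute $\Phi_{\gamma u^ng}$ near $\rho_1$. For $\zeta\in\R$, let $f(\zeta)$ be the flag obtained from $f_\infty$ by replacing its $k$-plane with
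\[
\langle e_1,\ldots,e_{k-1},\ \zeta e_k+e_{k+1}\rangle .
\]
The flags $f(\zeta)$ and $f_\infty$ make up one fiber of $\cF\to\cF_k$. Since $\Delta_j^g\neq0$ for $j\neq k$, the matrix $E^{-1}\rho(g)E$ has a block decomposition $LDU'$ near $\rho_1$. Here $L$ and $U'$ are block lower and block upper unipotent, and the only block of size two is a block $M$ of $D$ in positions $k,k+1$. We have $\Delta_k^g=\Delta_{k-1}^gM_{11}$. So $M_{11}$ vanishes at $\rho_1$, and $M_{21}$ does not. Put $z=M_{11}/M_{21}$. Then
\[
E^{-1}\rho(g)Ef_\infty=Lf(z),\qquad z(\rho_1)=0,\qquad dz|_{T_{\rho_1}Z}\neq0 .
\]
Let $\kappa$ be the ratio of the $k$th to the $(k+1)$st diagonal entry of $A$, so that $|\kappa|>1$. Put $L_n=A^nLA^{-n}$. Then
\begin{equation}\label{formula}
\rho(\gamma u^ng)x(\rho)=\rho(\gamma)EL_nf(\kappa^nz).
\end{equation}
By (U1), $L_n\to1$ and $\kappa^{-n}\to0$ in the $C^1$ topology on a fixed neighborhood of $\rho_1$.

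We now treat $\kappa^nz$ as an independent variable. Define
\begin{align*}
H_n(\rho,\zeta)&=\bigl(x(\rho),\rho(\gamma)EL_nf(\zeta)\bigr),\\
H_\infty(\rho,\zeta)&=\bigl(x(\rho),\rho(\gamma)Ef(\zeta)\bigr).
\end{align*}
As $\zeta$ varies, $H_\infty(\rho,\zeta)$ runs through the fiber of $p_k$ containing $\Phi_\gamma(\rho)$, and it omits only $\Phi_\gamma(\rho)$. For $\rho\in Z$ this fiber contains exactly one point of $O_w$, and that point is not $\Phi_\gamma(\rho)$. In particular $H_\infty(\rho_1,\zeta_1)\in O_w$ for a unique $\zeta_1\in\R$.

The map $p_k\circ H_\infty=p_k\circ\Phi_\gamma$ is transverse to $\bar O$ at $\rho_1$, and $\partial H_\infty/\partial\zeta$ spans the kernel of $dp_k$. Since $O_w$ maps diffeomorphically onto $\bar O$, it follows that $H_\infty$ is transverse to $O_w$ at $(\rho_1,\zeta_1)$. Near this point, $H_\infty^{-1}(O_w)$ is the graph of a function on $Z$. The differential of $z$ is nonzero on this graph. Therefore
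\[
(\rho,\zeta)\mapsto\bigl(H_\infty(\rho,\zeta),\,z(\rho)\bigr)
\]
meets $O_w\times\{0\}$ transversally at $(\rho_1,\zeta_1)$.

The maps
\[
(\rho,\zeta)\mapsto\bigl(H_n(\rho,\zeta),\,z(\rho)-\kappa(\rho)^{-n}\zeta\bigr)
\]
converge to this one in the $C^1$ topology near $(\rho_1,\zeta_1)$. So for large $n$ they also meet $O_w\times\{0\}$ transversally at a nearby point. The second component vanishes exactly on the graph $\zeta=\kappa^nz(\rho)$. By \eqref{formula}, the restriction of $H_n$ to this graph is $\Phi_{\gamma u^ng}$. Hence $\Phi_{\gamma u^ng}$ meets $O_w$ transversally at a point of $U$.
\end{proof}

\subsection{Instability}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{generic}, every neighborhood of the given representation contains a generic representation $\rho_0$ that still has a $k$-rotation for every $k$. We may choose $U$ inside that neighborhood. By Proposition \ref{descent}, some $\Phi_\gamma$ meets the diagonal transversally at a point $\rho_1\in U$.

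The elements $\gamma$ and $u$ do not commute. Otherwise $\rho(\gamma)$ would preserve the eigenlines of $\rho(u)$ for every $\rho\in U$. Then $\Phi_\gamma$ would take all its values in the diagonal, which contradicts transversality. So $\gamma$ and $u$ generate a free group of rank two. Its image under $\rho_1$ fixes the flag $x(\rho_1)$ and is therefore solvable. Thus $\rho_1$ is not faithful. By Lemma \ref{zass}, $U$ also meets $\cE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
Let $\mathcal N_k\subset\cZ$ be the open set of representations whose image contains a $k$-rotation. Then $\cS_k$ is the complement of its closure, and $\cE\subset\mathcal N_k$.

Let $V$ be a nonempty open set disjoint from all the $\cS_k$. Each $\mathcal N_k$ is dense in $V$, so $V$ meets $\bigcap_k\mathcal N_k$. By Theorem \ref{main}, $V$ meets $\cE$. This proves (1).

The open set $\cS_k$ is disjoint from $\cE$. So its elements have discrete image, and they are faithful by Lemma \ref{zass}. This proves (2). Statement (3) follows from Lemma \ref{generic}.
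\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
If (3) holds, then $\rho\in\cS_1$, and Theorem \ref{dich} gives (1) and (2). Suppose that (3) fails. Having a non-real eigenvalue is an open condition, so arbitrarily near $\rho$ there is a generic representation for which some element has one. By Lemma \ref{generic} this element is a $1$-rotation or a $2$-rotation, and its inverse is of the other kind. By Theorem \ref{main}, both (1) and (2) fail.
\end{proof}

\section{Primitive stable representations}

We now turn to the action of $\Out(\Gamma)$. In this section $\Gamma$ is free of rank $r\geq3$. Every proper free factor is contained in one of rank $r-1$, and the latter is non-abelian.

\begin{proof}[Proof of Theorem \ref{red}]
A dense subgroup contains $k$-rotations for all $k$, which gives one inclusion. Conversely, suppose that $\rho(A)$ contains $k$-rotations for all $k$. We may assume that $\Gamma=A*\langle y\rangle$. Perturb $\rho|_A$ to be Zariski dense and apply Theorem \ref{main} to it, keeping $\rho(y)$ fixed. This shows that $\rho$ is a limit of redundant representations.

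Let $m=3$. Suppose that the image of a primitive element has a non-real eigenvalue. Choose a free factor $A$ of rank $r-1$ containing that element. The proof of Corollary \ref{three} shows that $\rho|_A$ is a limit of representations with dense image. Conversely, if $\rho(A)$ is dense, then the primitive elements $yw$, $w\in A$, have dense image. So one of them has a non-real eigenvalue.

Finally, if $\rho(A)$ is dense, choose distinct $w_n\in A$ with $\rho(w_n)\to1$. Let $\varphi_n$ be the automorphism that fixes $A$ and sends $y$ to $yw_n$. The $\varphi_n$ are distinct in $\Out(\Gamma)$, and $\rho\circ\varphi_n\to\rho$. So a domain of discontinuity contains no redundant character. Being open, it also avoids the closure of the redundant set.
\end{proof}

For Theorem \ref{lub}, fix a basis $x_1,\ldots,x_{r-1},a$ of $\Gamma$ and put
\[
b=x_1^2\cdots x_{r-1}^2\,a .
\]
Both $a$ and $b$ are primitive. They represent the two boundary components of a compact non-orientable surface $\Sigma$ with fundamental group $\Gamma$. Let $\Omega_1$ be the set of bi-infinite reduced words that contain neither $b^2$ nor $b^{-2}$. Let $\Omega_2$ be the set of those that contain neither $a^2$ nor $a^{-2}$.

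\begin{lemma}\label{two}
Suppose that $\rho$ is $1$-dominated on $\Omega_1$ and $2$-dominated on $\Omega_2$. Then the restriction of $\rho$ to each proper free factor is $1$-Anosov or $2$-Anosov. Moreover the axis of each primitive element lies in $\Omega_1$ or in $\Omega_2$.
\end{lemma}

\begin{proof}
Consider a cyclically reduced word that contains one of $a^{\pm2}$ and one of $b^{\pm2}$. Its Whitehead graph contains the cycle
\[
a,\ x_1^{-1},\ x_1,\ x_2^{-1},\ x_2,\ \ldots,\ x_{r-1}^{-1},\ x_{r-1},\ a^{-1},
\]
which passes through all vertices. By Section \ref{wh}, the word is not conjugate into a proper free factor. This proves the last assertion.

Let $A$ be a free factor of rank $r-1$ and consider its Stallings core graph. This graph is connected, has rank at least two, and has no vertex of valence one. So any two reduced paths in it lie on a common cyclically reduced loop. It follows that the labels of its bi-infinite reduced paths all lie in $\Omega_1$ or all lie in $\Omega_2$. Hence \eqref{gap} holds on a conjugate of $A$, with $k=1$ or $k=2$.
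\end{proof}

The next lemma uses a strip deformation; see \cite{DGK} for this construction and its history. We write $\SL^\pm(2,\R)$ for the group of real matrices with determinant $\pm1$.

\begin{lemma}\label{strip}
There are representations $\rho_1,\rho_2:\Gamma\to\SL^\pm(2,\R)$, with the same determinant, that satisfy the following.
\begin{enumerate}
\item $\rho_1$ is convex cocompact, $\rho_2(a)$ is unipotent, and $\rho_1(b),\rho_2(b)$ are hyperbolic with the same eigenvalues.
\item $\|\rho_2(w)\|\geq ce^{\epsilon|w|}$ for the subwords $w$ of elements of $\Omega_2$.
\item $\|\rho_1(w)\|/\|\rho_2(w)\|\geq ce^{\epsilon|w|}$ for the subwords $w$ of elements of $\Omega_1$.
\item $\rho_i(x_1)$ has eigenvalues $\nu_i,-\nu_i^{-1}$, where $|\nu_i|>1$ and $\nu_1\nu_2>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_2$ be a complete hyperbolic structure on the interior of $\Sigma$, with a cusp at $a$ and a funnel at $b$. Choose disjoint geodesics, with both ends in the cusp, that cut $X_2$ into ideal triangles and one annulus containing the funnel. Replace each of these geodesics by the strip
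\[
\bigl([0,\tau]\times\R,\ \cosh^2t\,ds^2+dt^2\bigr),\qquad\tau>0,
\]
and call the resulting surface $X_1$. Collapsing the strips by $(s,t)\mapsto t$ gives a proper $1$-Lipschitz map $F:X_1\to X_2$, so $X_1$ is complete. Every loop around $a$ crosses a strip and has length at least $\tau$. So $X_1$ has no cusp.

Lift the holonomy of $X_2$ to a representation $\rho_2$ with $\tr\rho_2(a)=2$. Lift the holonomy of $X_1$ to $\rho_1$ by continuity in $\tau$. The annulus is unchanged, so (1) holds. The element $x_1$ is a glide reflection for every $\tau\geq0$, which gives (4).

Up to a bounded error, $2\log\|\rho_i(w)\|$ is the distance from a base point to its image under $\rho_i(w)$. Statement (2) is then Minsky's argument in \cite[Section 4]{Mi}. A deep excursion into the cusp forces $w$ to contain a high power of $a^{\pm1}$, and geodesics that stay in a compact part of $X_2$ are uniform quasigeodesics for the word metric.

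For (3), take a base point $o$ in the lifted convex core of $X_1$ and consider the segment $[o,\rho_1(w)o]$. Its length is comparable to $|w|$. The convex core is compact, so the segment spends bounded time in each lifted triangle and each lifted strip. A long stay in a lift of the annulus would force $w$ to contain a high power of $b^{\pm1}$. So there is $T$, independent of $w$, such that every subsegment of length $T$ crosses a strip completely.

On such a subsegment, let $v$ be the size of the $s$-component of the unit tangent vector, with $v=0$ outside the strips. Then $\int v\geq\tau$. The map $F$ shortens the subsegment by
\[
\int\bigl(1-\sqrt{1-v^2}\bigr)\geq\frac12\int v^2\geq\frac{\tau^2}{2T}.
\]
Summing over consecutive subsegments gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{lub}]
Let $\rho_0=\rho_1\oplus\rho_2\oplus1_{m-4}$, which takes values in $G$. The singular values of $\rho_0(w)$ are $\|\rho_1(w)\|^{\pm1}$, $\|\rho_2(w)\|^{\pm1}$ and $m-4$ ones. By Lemma \ref{strip}, $\rho_0$ is $1$-dominated on $\Omega_1$ and $2$-dominated on $\Omega_2$. By Section \ref{dom}, the same holds with uniform constants on a neighborhood $V$ of $\rho_0$. By Lemma \ref{two}, every $\rho\in V$ is $1$-Anosov or $2$-Anosov on each proper free factor. In particular $\rho$ is not redundant.

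By Lemma \ref{strip}(4), no ratio of two eigenvalues of $\rho_0(x_1)$ equals $-1$. So squaring is a local diffeomorphism of $G$ at $\rho_0(x_1)$. By varying $\rho(x_1)$ and $\rho(a)$, we can therefore prescribe $\rho(a)$ and $\rho(b)$ independently, near $\rho_0(a)$ and $\rho_0(b)$.

The matrix $\rho_0(a)$ has a unipotent block in positions $2,\ldots,m-1$. This block is the sum of a $2\times2$ Jordan block and an identity matrix. So arbitrarily near $\rho_0(a)$ there is a matrix that is a $k$-rotation for every even $k\leq m-2$. The matrix $\rho_0(b)$ is diagonalizable. It has a double eigenvalue in positions $1,2$ and the eigenvalue $1$ in positions $3,\ldots,m-2$. So arbitrarily near $\rho_0(b)$ there is a matrix that is a $k$-rotation for every odd $k\leq m-3$.

We obtain a nonempty open set $U\subset V$ on which, for every $k\leq m/2$, one of the primitive elements $a,b$ is sent to a $k$-rotation. By Section \ref{dom}, no representation in $U$ is primitive stable. We shrink $U$ so that $U\subset\cZ$. Then its image in the character variety is open.

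Let $\ell_\rho(w)$ be the translation length of $\rho(w)$ on the symmetric space, and let $\|w\|$ be the cyclically reduced length of $w$. Let $\mathcal D$ be the set of characters that have a neighborhood on which $\ell_\rho(w)\geq c\|w\|$ for all primitive $w$, with one constant $c>0$. This set is open and $\Out(\Gamma)$-invariant. The proof of \cite[Theorem 3.3]{Mi}, recalled in \cite[Section 5]{KK}, uses only this inequality and shows that $\Out(\Gamma)$ acts properly discontinuously on $\mathcal D$. By Lemma \ref{two} and the uniform domination on $V$, the image of $U$ lies in $\mathcal D$.
\end{proof}

\end{document}
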